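\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section} \numberwithin{theorem}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Dev}{Dev}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Regularity of an anisotropic area-Dirichlet free boundary problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study minimizers of an elliptic Dirichlet integral plus an anisotropic perimeter, with or without a volume constraint. We prove that in dimensions two and three they are locally Lipschitz and the free boundary has no singular point. For $n\geq4$ the singular set has zero $\cH^{n-3}$ measure, Lipschitz continuity can fail, and the optimal regularity is $C^{1/2}$.
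\end{abstract}

\maketitle

\section{Introduction}

Fix an open set $\Omega\subset\R^n$, $n\geq2$. A pair $S=(A,u)$ is called admissible if $A$ has locally finite perimeter in $\Omega$, $u\in H^1_{loc}(\Omega)$, and
\[
u\geq0\ \text{ a.e. in }A,\qquad u\leq0\ \text{ a.e. in }\Omega\setminus A.
\]
Let $a(x)$ be a symmetric positive definite matrix which is locally Lipschitz in $x$, and write $|\xi|_a^2=a(x)\xi\cdot\xi$. Let $\phi$ be an elliptic norm on $\R^n$. This means that $\phi$ is smooth away from the origin and that $D^2\phi(\nu)$ is positive definite on $\nu^\perp$. For open sets $U\subset\subset\Omega$ we define
\begin{equation}\label{energy}
E(S;U)=\int_U|\nabla u|_a^2+P_\phi(A;U),\qquad
P_\phi(A;U)=\int_{\partial^*A\cap U}\phi(\nu_A)\,d\cH^{n-1}.
\end{equation}
Here $\partial^*A$ is the reduced boundary of $A$ in $\Omega$ and $\nu_A$ is its outer normal. The Euclidean perimeter is denoted by $P$.

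A competitor for $S$ in $U$ is an admissible pair $T=(F,v)$ which coincides with $S$ outside a compact subset of $U$. We call $S$ a minimizer if $E(S;U)\leq E(T;U)$ for all such $U$ and $T$. We call $S$ a constrained minimizer if this is required only when $|F\cap U|=|A\cap U|$. Thus every minimizer is a constrained minimizer. The one-phase problem, in which all functions are nonnegative, is included, since replacing $v$ by $v^+$ does not increase the energy.

The free boundary $\partial A$ is the closure of $\partial^*A$ in $\Omega$, and its singular set is $\Sigma=\partial A\setminus\partial^*A$. Our main result is the following.

\begin{theorem}\label{main}
Let $(A,u)$ be a constrained minimizer of \eqref{energy}. Then $u\in C^{1/2}_{loc}(\Omega)$, the set $\Sigma$ is closed in $\Omega$, and $u$ is locally Lipschitz in $\Omega\setminus\Sigma$. The reduced boundary is a $C^2$ hypersurface, and it is smooth if $a$ is smooth. Moreover:
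\begin{enumerate}
\item If $n\leq3$, then $\Sigma$ is empty. In particular $u$ is locally Lipschitz in $\Omega$.
\item If $n\geq4$, then every compact subset of $\Sigma$ has Hausdorff dimension less than $n-3$. In particular $\cH^{n-3}(\Sigma)=0$.
\end{enumerate}
\end{theorem}

No relation between $a$ and $\phi$ is assumed. Both the restriction $n\leq3$ and the exponent $1/2$ are optimal.

\begin{theorem}\label{examples}
In each of the following cases, \eqref{energy} has a minimizer $(A,u)$ in $\R^n$ such that $A$ is a cone and $u$ is nonnegative, nonzero and homogeneous of degree $1/2$:
\begin{enumerate}
\item $n\geq4$, $a$ is the identity, and $\phi$ is a suitable analytic elliptic norm;
\item $n\geq8$, $\phi$ is the Euclidean norm, and $a$ is a suitable constant matrix.
\end{enumerate}
The singular set is a linear subspace of dimension $n-4$ and $n-8$, respectively.
\end{theorem}

For $n\geq4$ we do not determine the largest possible dimension of $\Sigma$, which lies between $n-4$ and $n-3$. That question is open already for $u\equiv0$, see \cite{DR}. In this special case the bound of Theorem \ref{main} is due to Schoen, Simon and Almgren \cite{SSA} (see also \cite{Fi}), and Morgan \cite{Mo} found a singular minimizing cone in $\R^4$.

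The isotropic problem, with $a=I$ and $\phi=|\cdot|$, was studied by Athanasopoulos, Caffarelli, Kenig and Salsa \cite{ACKS}. They proved that $u$ is Lipschitz in every dimension. The Dirichlet integral is then of lower order than the area, so the theory of almost minimal boundaries applies. Jiang \cite{Ji} treated the one-phase problem with a volume constraint, and sign changing state functions and eigenvalues were treated in \cite{DV,DLPV}. These Lipschitz estimates use the fact that the curvature in the free boundary condition is the Laplacian of the distance function. This link is lost when $a$ and $\phi$ are unrelated. Direct comparison gives only $u\in C^{1/2}$, and at this exponent the two terms in \eqref{energy} scale in the same way. To our knowledge it was not known whether the Lipschitz estimate survives, or how large $\Sigma$ can be. Theorem \ref{examples} shows that the two terms can really balance at all scales. For singular sets in quasilinear Bernoulli problems, where there is no surface energy, see \cite{DNY}.

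Having no monotonicity formula, we do not reduce the problem to cones. Instead we compare a minimizer with its translates, an idea of Savin and Valdinoci \cite{SV}. It was applied to planar cones of a fractional perimeter-Dirichlet functional in \cite{CSV}, and was made quantitative for nonlocal perimeters in \cite{CiSV}. We use it to count singular points. The maximum of a minimizer and its translate by $h$ misses the least energy by at most $C|h|^2$. On the other hand, a ball of radius $r$ around a singular point forces a loss of order $r^{n-1}$ for some $|h|\leq r$. So there are at most $Cr^{3-n}$ disjoint such balls, and inserting this bound into the choice of the cutoff improves it to $o(r^{3-n})$.

The proof also applies to the drum of lowest frequency with an anisotropic perimeter, which Biskup and Procaccia \cite{BP} studied in the plane. For $|A|<\infty$, let $\lambda_1(A)$ be the infimum of $\int|\nabla u|^2$ over all $u\in H^1(\R^n)$ with $\int u^2=1$ which vanish a.e. outside $A$.

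\begin{corollary}\label{drum}
Suppose that $A$ minimizes $\lambda_1(A)+P_\phi(A;\R^n)$ among sets of finite measure. Then $\partial^*A$ is smooth, and $\Sigma$ satisfies (1) and (2) of Theorem \ref{main}.
\end{corollary}

The plan of the paper is as follows. In Section \ref{S2} we remove the volume constraint and prove density and compactness lemmas. Section \ref{S3} shows that flat points with small Dirichlet energy are regular. We estimate the singular set in Section \ref{S4} and finish the proofs of Theorem \ref{main} and Corollary \ref{drum} in Section \ref{S5}. The examples are constructed in Section \ref{S6}.

\section{Preliminaries}\label{S2}

Since Theorem \ref{main} is local, we assume that $M^{-1}I\leq a\leq MI$ and $\operatorname{Lip}(a)\leq M$. We write
\[
\mu_S=|\nabla u|^2dx+\cH^{n-1}|_{\partial^*A},\qquad D(x,r)=\int_{B_r(x)}|\nabla u|^2,
\]
and we measure the failure of minimality by
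\[
\Dev(S;U)=\sup\{E(S;U)-E(T;U):T\text{ is a competitor for }S\text{ in }U\}.
\]
Competitors in disjoint sets can be combined. Hence, for disjoint open subsets $U_1,\dots,U_N$ of $U$,
\begin{equation}\label{superadd}
\sum_i\Dev(S;U_i)\leq\Dev(S;U).
\end{equation}
We say that $S$ is a $\Lambda$-minimizer in $U$ if $\Dev(S;B_r(x))\leq\Lambda r^n$ for all $B_r(x)\subset\subset U$. The rescaled pair
\[
S_{x,r}=\bigl((A-x)/r,\ r^{-1/2}u(x+r\,\cdot)\bigr)
\]
is then a $\Lambda r$-minimizer for the matrix $a(x+r\,\cdot)$. This matrix obeys the same bounds as $a$ if $r\leq1$ or if $a$ is constant.

The volume constraint is removed by a deformation at a distant point, as in \cite{Al} and \cite[Lemma 2.1]{Ji}.

\begin{lemma}\label{volume}
Let $S$ be a constrained minimizer. Then $\dv(a\nabla u)=0$ in $\Omega\setminus\partial A$, and each $x_0\in\partial A$ has a neighborhood in which $S$ is a $\Lambda$-minimizer for some $\Lambda$.
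\end{lemma}

\begin{proof}
In a ball which misses $\partial A$, the function $u$ has one sign. The solution of $\dv(a\nabla w)=0$ with the same boundary values has the same sign, so it gives a competitor, and $u=w$.

The measure $D\chi_A$ is nonzero and has no atoms. So there is a field $X\in C_c^\infty(\Omega\setminus\{x_0\};\R^n)$ with $\int_A\dv X=1$. Transporting $S$ by $x\mapsto x+tX(x)$ changes the volume by $t+O(t^2)$ and the energy by $O(|t|)$. Let $B_r(x)$ lie in a small neighborhood of $x_0$ which misses the support of $X$. A competitor in $B_r(x)$ changes the volume by at most $|B_r|$, so the volume can be restored with $|t|\leq Cr^n$, at a cost of at most $Cr^n$.
\end{proof}

To keep the sign condition in our constructions we use a truncation. For a Lipschitz function $\psi\geq0$, put
\[
[w]_\psi=(w-\psi)^+-(w+\psi)^-.
\]
Then $[w]_\psi=w$ where $\psi=0$, and $|\nabla[w]_\psi|_a\leq|\nabla w|_a+|\nabla\psi|_a$. The pair $(F,[w]_\psi)$ is admissible provided that $w\geq-\psi$ in $F$ and $w\leq\psi$ outside $F$.

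\begin{lemma}\label{upper}
Let $S$ be a $\Lambda$-minimizer in $U$ and let $U'\subset\subset U$. There is $L$ such that
\begin{equation}\label{growth}
\mu_S(B_r(x))\leq Lr^{n-1}
\end{equation}
for all balls $B_r(x)\subset U'$.
\end{lemma}

\begin{proof}
Let $B_{2r}(x)\subset\subset U$ with $r\leq1$. We omit $x$ from the notation. Let $w$ equal $u$ outside $B_r$ and solve $\dv(a\nabla w)=0$ in $B_r$. By the coarea formula there is $|t|<r^{1/2}$ with
\[
P(\{w>t\};B_r)\leq r^{-1/2}\int_{B_r}|\nabla w|\leq Cr^{\frac{n-1}2}D(2r)^{\frac12}.
\]
Let $F$ equal $\{w>t\}$ in $B_r$ and $A$ outside $B_r$. Take $0\leq\psi\in C_c^\infty(B_{2r})$ with $\psi=r^{1/2}$ in $B_r$ and $|\nabla\psi|\leq Cr^{-1/2}$. Comparison with $(F,[w]_\psi)$ gives
\begin{equation}\label{replace}
\int_{B_r}|\nabla(u-w)|_a^2+P_\phi(A;B_r)\leq Cr^{\frac{n-1}2}D(2r)^{\frac12}+Cr^{n-1},
\end{equation}
where $C$ may depend on $\Lambda$. Also $|\nabla w|^2\leq Cr^{-n}D(r)$ in $B_{r/2}$. Thus $d(\rho)=\rho^{1-n}D(\rho)$ satisfies, for $\rho=2r$ and $\theta\leq1/4$,
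\[
d(\theta\rho)\leq C\theta\,d(\rho)+C\theta^{1-n}\bigl(d(\rho)^{1/2}+1\bigr).
\]
For a small fixed $\theta$ the right side is at most $\frac12d(\rho)+C'$. By iteration $d$ is bounded, uniformly for $x\in U'$. Then \eqref{replace} bounds the perimeter.
\end{proof}

From now on $L$ is fixed, and $\cA(U,\Lambda)$ denotes the class of $\Lambda$-minimizers in $U$ which satisfy \eqref{growth} for all balls in $U$. Unless stated otherwise, constants depend only on $n,\phi,M,L$. By Morrey's lemma, the functions in this class have locally uniformly bounded $C^{1/2}$ seminorms. They vanish on $\partial A$, because both $A$ and its complement have positive measure near each point of $\partial A$.

\begin{lemma}\label{density}
There is $c_0>0$ with the following property. If $S\in\cA(U,\Lambda)$, $x\in\partial A$, $B_r(x)\subset\subset U$ and $\Lambda r\leq c_0$, then
\[
|A\cap B_r(x)|\geq c_0r^n,\qquad|B_r(x)\setminus A|\geq c_0r^n.
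\]
\end{lemma}

\begin{proof}
By continuity in $x$ and the symmetry $(A,u)\mapsto(U\setminus A,-u)$, it suffices to prove the first inequality for $x=0\in\partial^*A$. Set
\[
m(r)=r^{-n}|A\cap B_r|,\qquad e(r)=r^{1-n}\Bigl(\int_{B_r}|\nabla u^+|^2+P(A;B_r)\Bigr).
\]
If $m(r)\leq|B_1|/2$, the relative isoperimetric inequality gives
\begin{equation}\label{iso}
m(r)\leq Ce(r)^{\frac n{n-1}},
\end{equation}
and we claim that
\begin{equation}\label{small}
e(r/2)\leq Cm(r)^{\frac1{2n}}e(r)+C\Lambda r.
\end{equation}
Scale to $r=1$ and write $m=m(1)$, $e=e(1)$. By \eqref{iso}, $m\leq Cm^{1/n}e$. Since $u^+$ vanishes outside $A$, the H\"older and Sobolev--Poincar\'e inequalities give
\[
\int_{B_1}(u^+)^2\leq m^{1/n}\|u^+\|^2_{L^{2n/(n-1)}(B_1)}\leq Cm^{1/n}e.
\]
Choose $\rho\in(\frac12,\frac34)$ such that the perimeter of $A\setminus B_\rho$ on $\partial B_\rho$ is at most $4m$. Choose a cutoff $0\leq\zeta\leq1$ which vanishes in $B_{3/4}$ and equals $1$ near $\partial B_1$. Comparison with $(A\setminus B_\rho,\zeta u^+-u^-)$ yields
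\[
e(1/2)\leq C\bigl(e^{1/2}\|u^+\|_{L^2(B_1)}+\|u^+\|_{L^2(B_1)}^2+m+\Lambda\bigr),
\]
which proves \eqref{small}.

Fix a small $\varepsilon$, and then a much smaller $c_0$. By \eqref{small} and \eqref{iso}, the inequalities $m(\rho)\leq\varepsilon$ and $e(\rho)\leq\varepsilon$ pass from any $\rho\leq r$ to $\rho/2$. If $m(r)<c_0$, they hold at $\rho=r/2$, by \eqref{small} and $e(r)\leq L$. Hence $m(2^{-j}r)\leq\varepsilon$ for all $j\geq1$. This is impossible, since $A$ has density $1/2$ at $0$.
\end{proof}

In particular $|\partial A|=0$. We may therefore take $A$ to be open, namely a union of components of $U\setminus\partial A$.

\begin{lemma}\label{compact}
Let $S_k=(A_k,u_k)$ be admissible in $B_R$, with $\sup_k\mu_{S_k}(B_R)<\infty$. Suppose that $A_k\to A$ in $L^1$, that $u_k\to u$ and $a_k\to a$ uniformly, and that $\Dev(S_k;B_R)\to0$, where $\Dev$ is computed with $a_k$. Then $S=(A,u)$ satisfies $\Dev(S;B_R)=0$, and $\nabla u_k\to\nabla u$ in $L^2_{loc}(B_R)$.
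\end{lemma}

\begin{proof}
Clearly $S$ is admissible. Let $(F,v)$ be a competitor which equals $S$ outside $B_r$, $r<R$. After passing to a subsequence we find $\rho\in(r,R)$ such that the set $F_k=(F\cap B_\rho)\cup(A_k\setminus B_\rho)$ has perimeter $o(1)$ on $\partial B_\rho$. Take cutoffs $\zeta\in C_c^\infty(B_\rho)$ and $\zeta_1\in C_c^\infty(B_R)$, with values in $[0,1]$, which equal $1$ on $B_r$ and $B_\rho$ respectively. Put
\[
w_k=\zeta v+(1-\zeta)u_k,\qquad\psi_k=\|u_k-u\|_{L^\infty}\zeta_1.
\]
In $B_\rho$ we have $|w_k-v|\leq\psi_k$, so $(F_k,[w_k]_{\psi_k})$ is a competitor for $S_k$. Since
\[
\nabla w_k=\zeta\nabla v+(1-\zeta)\nabla u_k+(u-u_k)\nabla\zeta,
\]
comparison and convexity give
\[
\int\zeta|\nabla u_k|_a^2+P_\phi(A_k;B_\rho)\leq\int\zeta|\nabla v|_a^2+P_\phi(F;B_\rho)+o(1).
\]
Both terms on the left are lower semicontinuous, so $\Dev(S;B_R)=0$. The choice $(F,v)=S$ shows that both terms converge, and the strong convergence follows.
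\end{proof}

Suppose now that $S_k\in\cA(B_R,\Lambda_k)$, $\Lambda_k\to0$ and $0\in\partial A_k$. Then $u_k(0)=0$. By Lemma \ref{compact}, a subsequence converges to some $S\in\cA(B_R,0)$, in the sense that $A_k\to A$ in $L^1$, $a_k\to a$ uniformly, and $u_k\to u$ locally uniformly and in $H^1_{loc}$. We then write $S_k\to S$. By Lemma \ref{density}, every compact subset of $A$ lies in $A_k$ for large $k$, and the same holds for $B_R\setminus\overline A$ and $B_R\setminus\overline{A_k}$. In particular, limits of points of $\partial A_k$ belong to $\partial A$. We use the same notation on balls which exhaust $\R^n$.

\section{Regularity at flat points}\label{S3}

We say that $A$ is $\varepsilon$-flat in $B_r(x)$ if, for some unit vector $e$ and up to null sets,
\[
\{y\in B_r(x):(y-x)\cdot e<-\varepsilon r\}\subset A\cap B_r(x)\subset\{y:(y-x)\cdot e<\varepsilon r\}.
\]
A point of $\partial A$ is called regular if, near this point, $A$ is the subgraph of a $C^{1,\gamma}$ function for some $\gamma>0$. Let $\Sigma(S)$ be the closed set of the remaining points of $\partial A$. We shall see below that $\Sigma(S)=\partial A\setminus\partial^*A$.

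We recall the regularity theorem for almost minimizers of elliptic surface energies \cite{Bo,DS}.

\begin{theorem}\label{classical}
There are $\varepsilon_*,\theta_*,\gamma\in(0,1)$ and $C_*$, depending on $n$ and $\phi$, with the following property. Suppose that $0\in\partial A$, that $A$ is $\varepsilon_*$-flat in $B_1$, and that
\[
P_\phi(A;B_r(x))\leq P_\phi(F;B_r(x))+\varepsilon_*r^{n-\frac12}
\]
whenever $A\triangle F\subset\subset B_r(x)\subset\subset B_1$. Then, after a rotation, $A$ coincides in $B_{\theta_*}$ with the subgraph of a function whose $C^{1,\gamma}$ norm is at most $C_*$.
\end{theorem}

The theorem is usually stated with small excess in place of flatness. The present form follows by compactness. Indeed, if the hypotheses hold with $\varepsilon_k\to0$, a subsequence of the sets converges to a half-space with normal $e$. The anisotropic perimeters converge by the proof of Lemma \ref{compact}. Since $\phi(\nu)-\nabla\phi(e)\cdot\nu\geq c|\nu-e|^2$ for unit vectors $\nu$, the excess tends to zero.

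To apply this theorem we must show that the Dirichlet energy decays faster than $r^{n-1}$ at flat points. The scheme is similar to the one used for optimal design problems in \cite{DF,FJ}.

\begin{lemma}\label{decay}
There are $\theta,\delta\in(0,1)$ with the following property. Let $S\in\cA(B_1,\Lambda)$ and $0\in\partial A$. If $A$ is $\varepsilon_*$-flat in $B_1$ and $D(0,1)+\Lambda\leq\delta$, then $A$ is $\varepsilon_*$-flat in $B_\theta$ and
\begin{equation}\label{decayeq}
D(0,\theta)\leq\theta^{n-\frac12}D(0,1)+\Lambda/\delta.
\end{equation}
\end{lemma}

\begin{proof}
Fix a small $\theta$, and suppose that $S_k$ are counterexamples with $\delta=\delta_k\to0$. We may assume $S_k\to(A,0)$. Then $A$ minimizes $P_\phi$, is $\varepsilon_*$-flat in $B_1$, and $0\in\partial A$, so Theorem \ref{classical} applies to it. If $\theta$ is small in terms of $n$ and $\phi$, then $A$ is $\varepsilon_*/4$-flat in $B_{2\theta}$. Hence $A_k$ is $\varepsilon_*$-flat in $B_\theta$ for large $k$, and it is \eqref{decayeq} that fails. In particular $D_k=\int_{B_1}|\nabla u_k|^2$ is positive and $\Lambda_k/D_k\to0$.

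Let $v_k=D_k^{-1/2}u_k$. By flatness, each of $v_k^\pm$ vanishes on a fixed portion of $B_1$. So a subsequence of $v_k$ converges weakly in $H^1(B_1)$ and strongly in $L^2$ to some $v$, and $(A,v)$ is admissible.

Let $w\geq0$ be an $H^1$ function which vanishes outside $A$ and equals $v^+$ outside a compact set $K\subset B_{\theta_*}$. Let $\zeta\in C_c^\infty(B_{\theta_*})$, with $0\leq\zeta\leq1$ and $\zeta=1$ near $K$. Let $w_k$ be the translate of $w$ by a distance $t_k$ in the downward direction of the subgraph. If $t_k\to0$ slowly enough, then $\zeta w_k$ is supported in $A_k$. Therefore
\[
\bigl(A_k,\ D_k^{1/2}(\zeta w_k+(1-\zeta)v_k^+-v_k^-)\bigr)
\]
is a competitor for $S_k$. Since $(w_k-v_k^+)\nabla\zeta\to0$ in $L^2$ and $\Lambda_k/D_k\to0$, comparison and convexity give
\[
\limsup_{k\to\infty}\int\zeta|\nabla v_k^+|_a^2\leq\int\zeta|\nabla w|_a^2.
\]
Taking $w=v^+$, we get $v_k^+\to v^+$ in $H^1_{loc}(B_{\theta_*})$. Taking for $w$ the $a$-harmonic replacement of $v^+$ in a ball, we get $\dv(a\nabla v^+)=0$ in $A\cap B_{\theta_*}$. As $v^+$ vanishes on the $C^{1,\gamma}$ graph $\partial A$, the boundary gradient estimate \cite[Section 8.11]{GT} gives $|\nabla v^+|\leq C$ in $B_{\theta_*/2}$. The same argument applies to $v^-$. The failure of \eqref{decayeq} now implies
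\[
\theta^{n-\frac12}\leq\lim_{k\to\infty}\int_{B_\theta}|\nabla v_k|^2\leq C\theta^n,
\]
with $C$ independent of $\theta$. This is false for small $\theta$.
\end{proof}

\begin{proposition}\label{epsreg}
There is $\varepsilon_0>0$ with the following property. Let $S\in\cA(B_2,\Lambda)$ and $0\in\partial A$. If $A$ is $\varepsilon_0$-flat in $B_2$ and $D(0,2)+\Lambda\leq\varepsilon_0$, then $0$ is a regular point.
\end{proposition}

\begin{proof}
Let $x\in\partial A\cap B_1$, so that $A$ is $4\varepsilon_0$-flat in $B_1(x)$. Put $d_j=\theta^{j(1-n)}D(x,\theta^j)$. As long as Lemma \ref{decay} applies to $S_{x,\theta^j}$, it gives $d_{j+1}\leq\theta^{1/2}d_j+C\Lambda\theta^j$, and hence $d_{j+1}\leq C\varepsilon_0\theta^{(j+1)/2}$. For small $\varepsilon_0$ it therefore applies for every $j$, and
\[
D(x,r)\leq C\varepsilon_0r^{n-\frac12}\qquad\text{for }x\in\partial A\cap B_1,\ r\leq1.
\]

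Let $A\triangle F\subset\subset B_r(y)\subset\subset B_{1/4}$. We claim that
\[
P_\phi(A;B_r(y))\leq P_\phi(F;B_r(y))+C\varepsilon_0r^{n-\frac12}.
\]
This is trivial unless $B_r(y)$ contains a point $x\in\partial A$. In that case, Lemma \ref{density} and the Poincar\'e inequality for $u^\pm$ give $\int_{B_{3r}(x)}u^2\leq Cr^2D(x,3r)$. As in \cite[Lemma 4.1]{Ji}, the claim follows by comparison with $(F,\zeta u)$, where $\zeta$ is a cutoff which vanishes in $B_r(y)$ and equals $1$ near $\partial B_{2r}(y)$. For small $\varepsilon_0$, Theorem \ref{classical} applies to the dilated set $4A$.
\end{proof}

\begin{corollary}\label{usc}
If $S_k\to S$ in $B_R$, $x_k\in\Sigma(S_k)$ and $x_k\to x\in B_R$, then $x\in\Sigma(S)$.
\end{corollary}

\begin{proof}
We know that $x\in\partial A$. Suppose that $x$ is regular. The functions $u^\pm$ solve the equation on their sides of $\partial A$ and vanish on $\partial A$, so $u$ is Lipschitz near $x$. For a small $r$, the set $A$ is $\varepsilon_0/4$-flat in $B_{4r}(x)$ and $D(x,4r)<\varepsilon_0r^{n-1}/2$. Then Proposition \ref{epsreg} applies to $(S_k)_{x_k,r}$ for large $k$, a contradiction.
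\end{proof}

The blow-ups of $A$ at a point of $\partial^*A$ are half-spaces. By Corollary \ref{usc} every such point is regular, and hence $\Sigma(S)=\partial A\setminus\partial^*A$.

\section{Size of the singular set}\label{S4}

We first study blow-up limits. Until Theorem \ref{almost}, the matrix $a$ is constant and $S\in\cA(\R^n,0)$. Define
\begin{align*}
(A,u)\vee(F,v)&=(A\cup F,\max\{u,v\}),\\
(A,u)\wedge(F,v)&=(A\cap F,\min\{u,v\}).
\end{align*}
These operations preserve admissibility. They preserve the sum of the two Dirichlet integrals and do not increase the sum of the two perimeters, so
\begin{equation}\label{submod}
E(S\vee T;U)+E(S\wedge T;U)\leq E(S;U)+E(T;U).
\end{equation}
We write $S^h=(A+h,u(\cdot-h))$, and we denote by $K_\rho$ the open $\rho$-neighborhood of a set $K$.

\begin{lemma}\label{slide}
Let $K$ be compact, and let $\eta\in C_c^\infty(\R^n)$ equal $1$ near $K$. There is $\rho>0$ such that
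\[
\Dev(S\vee S^h;K_\rho)\leq C|h|^2\int|\nabla\eta|^2d\mu_S\qquad\text{for }|h|\leq\rho.
\]
The constant $C$ does not depend on $K$ or $\eta$.
\end{lemma}

\begin{proof}
Choose $\rho$ so that $\eta=1$ on $K_{2\rho}$ and $\rho|\nabla\eta|\leq1/2$. All energies below are computed in a ball $B_R$ containing the support of $\eta$. Let
\[
\Psi_\pm(x)=x\pm\eta(x)h,\qquad S_\pm=(\Psi_\pm(A),u\circ\Psi_\pm^{-1}).
\]
With $G=I\pm h\otimes\nabla\eta$, a change of variables gives
\[
E(S_\pm)=\int_{B_R}|G^{-T}\nabla u|_a^2\det G+\int_{\partial^*A\cap B_R}\phi(G^{-T}\nu_A)\det G\,d\cH^{n-1}.
\]
The integrands are smooth in $G$, and the first order terms cancel in the sum. Thus
\[
E(S_+)+E(S_-)-2E(S)\leq C|h|^2\int|\nabla\eta|^2d\mu_S.
\]
By minimality, $E(S_-)\geq E(S)$ and $E(S\wedge S_+)\geq E(S)$. Together with \eqref{submod}, this yields
\[
E(S\vee S_+)-E(S)\leq E(S_+)-E(S)\leq C|h|^2\int|\nabla\eta|^2d\mu_S.
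\]
Every competitor for $S\vee S_+$ in $B_R$ is a competitor for $S$, so the left side bounds $\Dev(S\vee S_+;B_R)$. Finally, $S_+=S^h$ in $K_\rho$.
\end{proof}

The next two lemmas bound the same quantity from below near singular points.

\begin{lemma}\label{rigid}
If $\Dev(S\vee S^h;B_1)=0$ for all $h\in B_1$, then $0\notin\Sigma(S)$.
\end{lemma}

\begin{proof}
Let $x,y\in\partial^*A\cap B_{1/2}$ have normals $\nu_1,\nu_2$, and put $h=x-y$. Both points are regular, so $u$ is Lipschitz near them. As $r\to0$, the pairs
\[
(S\vee S^h)_{x,r}=S_{x,r}\vee S_{y,r}
\]
converge to $(H_1\cup H_2,0)$, where $H_i=\{z:z\cdot\nu_i<0\}$. By Lemma \ref{compact}, $H_1\cup H_2$ minimizes $P_\phi$ in $B_1$.

Suppose that $\nu_1\neq\pm\nu_2$. Then the complement of $H_1\cup H_2$ is a wedge. Fill in a thin prism of this wedge, lying over the $(n-2)$-dimensional ball of radius $1/2$ in its edge. As cross section take the triangle with one side of length $\ell$ on each face. This changes $P_\phi$ by
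\[
c(n)\,\ell\,\bigl(\phi(\nu_1+\nu_2)-\phi(\nu_1)-\phi(\nu_2)\bigr)+O(\ell^2),
\]
which is negative for small $\ell$ by ellipticity. Hence $\nu_1=\pm\nu_2$.

So there is a unit vector $e$ with $\nu_A=\pm e$ on $\partial^*A\cap B_{1/2}$. In this ball $\chi_A$ depends only on $x\cdot e$. Having bounded variation, it jumps on a locally finite family of parallel hyperplanes. All points of these hyperplanes are regular.
\end{proof}

Fix a sequence $h_1,h_2,\dots$ which is dense in $B_1$.

\begin{lemma}\label{gap}
There is an integer $J$ such that, for all $x\in\Sigma(S)$ and $r>0$,
\[
\sum_{j=1}^J\Dev\bigl(S\vee S^{rh_j};B_r(x)\bigr)\geq J^{-1}r^{n-1}.
\]
\end{lemma}

\begin{proof}
Otherwise there are rescalings $S_k=S_{x_k,r_k}$ with $0\in\Sigma(S_k)$ and
\[
\Dev(S_k\vee S_k^{h_j};B_1)<1/k\qquad\text{for }j\leq k.
\]
A subsequence converges to some $T\in\cA(\R^n,0)$, and $0\in\Sigma(T)$ by Corollary \ref{usc}. For fixed $j$, Lemma \ref{compact} applies to the pairs $S_k\vee S_k^{h_j}$ and gives $\Dev(T\vee T^{h_j};B_1)=0$. A second application of that lemma extends this to all $h\in B_1$, which contradicts Lemma \ref{rigid}.
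\end{proof}

\begin{proposition}\label{count}
Let $K\subset\Sigma(S)$ be compact, and let $N(r)$ be the largest number of disjoint open balls of radius $r$ with centers in $K$. Then
\[
\lim_{r\to0}r^{n-3}N(r)=0.
\]
Consequently $\Sigma(S)=\emptyset$ if $n\leq3$, and $\cH^{n-3}(\Sigma(S))=0$ if $n\geq4$.
\end{proposition}

\begin{proof}
Let $\eta$ and $\rho$ be as in Lemma \ref{slide}, and let $r\leq\rho$. We sum Lemma \ref{gap} over $N(r)$ disjoint balls and use \eqref{superadd} to get
\[
J^{-1}r^{n-1}N(r)\leq\sum_{j=1}^J\Dev(S\vee S^{rh_j};K_\rho)\leq CJr^2\int|\nabla\eta|^2d\mu_S.
\]
Hence, for every $\eta\in C_c^\infty(\R^n)$ which equals $1$ near $K$,
\begin{equation}\label{capacity}
\limsup_{r\to0}r^{n-3}N(r)\leq CJ^2\int|\nabla\eta|^2d\mu_S.
\end{equation}
In particular the left side is finite. The set $K_r$ is covered by $N(r)$ balls of radius $3r$, so \eqref{growth} gives a constant $C_K$ with
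\[
\mu_S(K_r)\leq C_Kr^2\qquad\text{for }r\leq1.
\]

We now use this estimate to choose a better cutoff. Let $\eta_i\in C_c^\infty(K_{2^{-i}})$ equal $1$ on $K_{2^{-i-1}}$ and satisfy $|\nabla\eta_i|\leq C2^i$. At each point at most one of the gradients $\nabla\eta_i$ is nonzero. So $\eta=m^{-1}\sum_{i=1}^m\eta_i$ satisfies
\[
\int|\nabla\eta|^2d\mu_S\leq\frac C{m^2}\sum_{i=1}^m4^i\mu_S(K_{2^{-i}})\leq\frac{CC_K}m.
\]
Letting $m\to\infty$ in \eqref{capacity} proves the first assertion. The others follow because $K$ is covered by $N(r)$ balls of radius $2r$.
\end{proof}

We return to variable coefficients. The last step is a covering argument which goes back to Almgren (see the introduction of \cite{DM}).

\begin{theorem}\label{almost}
Let $S$ be a $\Lambda$-minimizer in $U$. Then every point of $\partial^*A$ is regular. If $n\leq3$, then $\Sigma(S)=\emptyset$. If $n\geq4$, then every compact set $K\subset\Sigma(S)$ has Hausdorff dimension less than $n-3$.
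\end{theorem}

\begin{proof}
By Lemma \ref{upper} we may shrink $U$ and assume $S\in\cA(U,\Lambda)$. The first assertion was proved in Section \ref{S3}. Let $K\subset\Sigma(S)$ be compact and nonempty. If $x_k\in K$ and $r_k\to0$, a subsequence of $S_{x_k,r_k}$ converges to some $T\in\cA(\R^n,0)$ with a constant matrix, and $0\in\Sigma(T)$. For $n\leq3$ this contradicts Proposition \ref{count}.

Let $n\geq4$. We claim that there are $s\in(0,n-3)$ and $r_0>0$ with the following property. For $x\in K$ and $r\leq r_0$, the set $K\cap B_r(x)$ is covered by finitely many balls with centers in $K$ whose radii satisfy $\sum_i\rho_i^s\leq r^s/2$.

If not, take counterexamples with $s_k\uparrow n-3$, $r_k\to0$ and $x_k\in K$, and a limit $T$ as above. By Proposition \ref{count}, $\Sigma(T)\cap\overline{B_1}$ is covered by finitely many open balls with $\sum_i(2\rho_i)^{n-3}<1/2$. By Corollary \ref{usc} these balls cover $r_k^{-1}(K-x_k)\cap B_1$ for large $k$. Discard those which miss this set. Recenter the others at points of the set and double their radii. Since $\sum_i(2\rho_i)^{s_k}<1/2$ for large $k$, we have a contradiction.

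Starting from a finite cover of $K$ and applying the claim repeatedly, we obtain $\cH^s(K)=0$.
\end{proof}

\section{Smoothness of the reduced boundary}\label{S5}

\begin{proof}[Proof of Theorem \ref{main}]
The H\"older continuity of $u$ and the assertions about $\Sigma$ follow from Lemmas \ref{volume} and \ref{upper} and Theorem \ref{almost}. Near a point of $\partial^*A$, the free boundary is the graph of a $C^{1,\gamma}$ function $f$. The functions $u^\pm$ solve $\dv(a\nabla u^\pm)=0$ on its two sides and vanish on it. So they are $C^{1,\gamma}$ up to the graph, and $u$ is locally Lipschitz in $\Omega\setminus\Sigma$.

Transport $S$ by $x\mapsto x+tX(x)$, where $X$ is supported near this point. By Hadamard's formula, the derivative of the Dirichlet integral at $t=0$ is
\[
-\int_{\partial A}\bigl(|\nabla u^+|_a^2-|\nabla u^-|_a^2\bigr)X\cdot\nu_A\,d\cH^{n-1}.
\]
The Lagrange multiplier rule gives a constant $\lambda$ such that, in the weak sense,
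\begin{equation}\label{EL}
\dv_{\partial A}\nabla\phi(\nu_A)=|\nabla u^+|_a^2-|\nabla u^-|_a^2+\lambda.
\end{equation}
This is a quasilinear elliptic equation for $f$ with a $C^\gamma$ right side, so $f\in C^{2,\gamma}$. If $a$ is smooth and $f\in C^{j,\gamma}$, then $\nabla u^\pm\in C^{j-1,\gamma}$ up to the graph, and \eqref{EL} gives $f\in C^{j+1,\gamma}$. Hence $f$ is smooth.
\end{proof}

\begin{proof}[Proof of Corollary \ref{drum}]
Let $u\geq0$ attain $\lambda_1(A)$. It satisfies $-\Delta u\leq\lambda_1(A)u$ in $\R^n$, so it is bounded. Take $a=I$, and let $(F,v)$ be a competitor in a small ball $B_r(x)$ with less energy than $(A,u)$. Then $v^+$ vanishes outside $F$ and $\int(v^+)^2\geq1-Cr^n$. Hence
\[
\lambda_1(F)\leq\int|\nabla v|^2+Cr^n.
\]
The minimality of $A$ shows that $(A,u)$ is locally a $\Lambda$-minimizer, and Theorem \ref{almost} applies. On $\partial^*A$ equation \eqref{EL} holds with $\lambda=0$, and smoothness follows as before.
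\end{proof}

\section{Failure of Lipschitz continuity}\label{S6}

In this section we prove Theorem \ref{examples}. We start from a strictly minimizing cone and make it slightly narrower, so that its anisotropic mean curvature is positive. We then choose $a$ so that the positive solution in the cone is homogeneous of degree $1/2$. Minimality is proved with a sub-calibration of the kind used by De Philippis and Paolini \cite{DP}. For anisotropic minimizing cones without a Dirichlet term, see \cite{Mo,MY}.

Let $k=2$ in case (1) and $k=4$ in case (2). We write points of $\R^n$ as $(x,y,z)\in\R^k\times\R^k\times\R^{n-2k}$, and we put
\[
s=|x|=r\sin\theta,\qquad t=|y|=r\cos\theta,\qquad0\leq\theta\leq\pi/2.
\]
In case (1), let $p=3$ and let $\phi$ be the norm whose dual is
\[
\phi^\circ(x,y,z)=\sqrt{s^2+\delta t^2+|z|^2}+\sqrt{\delta s^2+t^2+|z|^2},
\]
with $\delta>0$ small. The norm $\phi^\circ$ is analytic away from the origin and elliptic, hence so is $\phi$. In case (2), let $p=5/2$ and let $\phi=\phi^\circ$ be the Euclidean norm.

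\begin{lemma}\label{sub}
Let $Y_1=(s^{p-1}x,-t^{p-1}y,0)$ and $X_1=Y_1/\phi^\circ(Y_1)$. Then $\dv X_1=g_1(\theta)/r$, where $g_1<0$ on $[0,\pi/4)$, $g_1>0$ on $(\pi/4,\pi/2]$, and $g_1'(\pi/4)>0$.
\end{lemma}

\begin{proof}
Write $N=\phi^\circ(Y_1)$. Then
\[
N^2\dv X_1=(p+k-1)(s^{p-1}-t^{p-1})N-s^p\partial_sN+t^p\partial_tN,
\]
and $g_1(\pi/4)=0$ by symmetry.

In case (1), as $\delta\to0$, the function $N$ converges to $s^3+t^3$ in $C^1$ on $\{r=1\}$, and smoothly near $\theta=\pi/4$. So it suffices to check the assertions for $\delta=0$. The right side is then
\[
(s-t)(s^4+s^3t-3s^2t^2+st^3+t^4),
\]
and the second factor is positive for $r>0$.

In case (2), $N=(s^5+t^5)^{1/2}$ and
\[
N^3\dv X_1=3(s^{13/2}-t^{13/2})-\tfrac{11}2(st)^{3/2}(s^{7/2}-t^{7/2}).
\]
This has the asserted sign when $st=0$. For $s=e^\tau$ and $t=e^{-\tau}$ it is odd in $\tau$, and for $\tau\geq0$ it equals
\[
6\sinh\tfrac{13\tau}2-11\sinh\tfrac{7\tau}2\geq\bigl(6\cdot\tfrac{13}7-11\bigr)\sinh\tfrac{7\tau}2=\tfrac17\sinh\tfrac{7\tau}2.\qedhere
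\]
\end{proof}

For $\kappa<1$ close to $1$, let $A_\kappa=\{s<\kappa t\}$ and $\theta_\kappa=\arctan\kappa$.

\begin{lemma}\label{tilt}
There is a field $X_\kappa$, of class $C^1$ in $\{r>0\}$, such that $\phi^\circ(X_\kappa)=1$, $X_\kappa\cdot\nu=\phi(\nu)$ on $\partial^*A_\kappa$, and $\dv X_\kappa=g_\kappa(\theta)/r$ with $g_\kappa(\theta_\kappa)>0$. As $\kappa\to1$, $g_\kappa\to g_1$ uniformly on $[0,\pi/2]$ and in $C^1$ near $\pi/4$.
\end{lemma}

\begin{proof}
Write $\phi(x,y,0)=\bar\phi(s,t)$ and $(\alpha,\beta)=\nabla\bar\phi(1,\kappa)$. Since $\bar\phi$ is convex and symmetric in its two variables, $\alpha\geq\beta$. Both numbers tend to $\bar\phi(1,1)/2$ as $\kappa\to1$. Define
\[
Y_\kappa=(\alpha\kappa^{-p}s^{p-1}x,-\beta t^{p-1}y,0),\qquad X_\kappa=Y_\kappa/\phi^\circ(Y_\kappa).
\]
The convergence of $g_\kappa$ is clear. On $\partial^*A_\kappa$ the normal $\nu$ is a positive multiple of $(x/s,-\kappa y/t,0)$, so $Y_\kappa=t^p\nabla\phi(\nu)$ and $X_\kappa=\nabla\phi(\nu)$ there.

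Write $X_\kappa=(f_1(\theta)x/s,-f_2(\theta)y/t,0)$. Then
\[
g_\kappa=f_1'\cos\theta+f_2'\sin\theta+(k-1)\Bigl(\frac{f_1}{\sin\theta}-\frac{f_2}{\cos\theta}\Bigr).
\]
By duality $f_1+\kappa f_2\leq\bar\phi(1,\kappa)$, with equality at $\theta_\kappa$. Hence the first two terms cancel at $\theta_\kappa$, and
\[
g_\kappa(\theta_\kappa)=(k-1)(\alpha/\kappa-\beta)/\cos\theta_\kappa>0.\qedhere
\]
\end{proof}

Next we construct the function, together with a field which controls its Dirichlet integral.

\begin{lemma}\label{harm}
There are $\kappa_0>0$, a function $w$ on $A_0=\{s<\kappa_0t\}$, and a field $Z_0$ which is locally Lipschitz in $\{r>0\}$, with the following properties. Both are independent of $z$ and compatible with rotations of $x$ and of $y$. The function $w$ is positive, harmonic, homogeneous of degree $1/2$, and zero on $\partial A_0$. The field $Z_0$ is homogeneous of degree $-1/2$, does not vanish on $\partial^*A_0$, and satisfies
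\[
Z_0=\nabla w\ \text{ in }A_0,\qquad\dv Z_0\leq0\ \text{ in }\{r>0\}.
\]
\end{lemma}

\begin{proof}
Put $\sigma=s^2/r^2$. The function $w=r^{1/2}\Phi(\sigma)$ is harmonic in $\{t>0\}$ if
\[
\sigma(1-\sigma)\Phi''+\bigl(\tfrac k2-k\sigma\bigr)\Phi'+\tfrac14\bigl(k-\tfrac34\bigr)\Phi=0.
\]
Take the hypergeometric series $\Phi={}_2F_1(-\frac14,k-\frac34;\frac k2;\sigma)$. For $j\geq1$ its coefficient of $\sigma^j$ is negative and has size comparable to $j^{k/2-2}$. So $\Phi'<0$ on $[0,1)$, and $\Phi$ decreases from $1$ to $-\infty$. Its only zero is simple and determines $\kappa_0$.

Let $\zeta(\theta)$ be a smooth cutoff which equals $1$ on a neighborhood of $[0,\arctan\kappa_0]$ and vanishes near $\pi/2$. Set
\[
Z_0=\zeta\nabla w-b\,(s-\kappa_0t)^+r^{-5/2}(x,y,0).
\]
By Euler's identity,
\[
\dv Z_0=\nabla\zeta\cdot\nabla w-b\bigl(2k-\tfrac32\bigr)(s-\kappa_0t)^+r^{-5/2}.
\]
The first term is $O(r^{-3/2})$ and is supported where $s-\kappa_0t\geq cr$. So $\dv Z_0\leq0$ if the constant $b$ is large.
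\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
Let $Q(x,y,z)=(\kappa_0x/\kappa,y,z)$. This linear map sends $A=A_\kappa$ onto $A_0$. Put
\[
a=Q^{-2},\qquad u=\varepsilon\chi_A\,w\circ Q,\qquad Z=\varepsilon\,Q(Z_0\circ Q).
\]
Then $Z=\nabla u$ in $A$. The function $\dv(aZ)=\varepsilon(\dv Z_0)\circ Q$ vanishes in $A$ and is nonpositive elsewhere. Moreover
\[
|Z|_a^2=\varepsilon^2|Z_0\circ Q|^2=\varepsilon^2q_\kappa(\theta)/r.
\]
For $\kappa$ near $1$, the functions $q_\kappa$ are bounded in the Lipschitz norm and $q_\kappa(\theta_\kappa)\geq c>0$. We choose
\[
\varepsilon^2=g_\kappa(\theta_\kappa)/q_\kappa(\theta_\kappa),
\]
which is positive and tends to zero as $\kappa\to1$. The function $g_\kappa-\varepsilon^2q_\kappa$ vanishes at $\theta_\kappa$. It converges to $g_1$ uniformly, and in the Lipschitz norm near $\pi/4$. By Lemma \ref{sub} we can fix $\kappa<1$ such that
\begin{equation}\label{sign}
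\dv X_\kappa\leq|Z|_a^2\ \text{ in }A,\qquad\dv X_\kappa\geq|Z|_a^2\ \text{ outside }A.
\end{equation}

Let $(F,v)$ be a competitor in a ball $B_R$. We may replace $v$ by $v^+$, so that $v\geq0$ and $\nabla v=0$ a.e. outside $F$. Then
\[
|\nabla v|_a^2\geq2aZ\cdot\nabla v-\chi_F|Z|_a^2,\qquad\phi(\nu_F)\geq X_\kappa\cdot\nu_F,
\]
and both are equalities for $(A,u)$. We subtract and integrate by parts. The set $\{r=0\}$ contributes nothing, since it has codimension at least four, $X_\kappa$ is bounded, and $Z\in H^1_{loc}(\R^n)$. We obtain
\begin{align*}
E((F,v);B_R)-E((A,u);B_R)\geq{}&-2\int(v-u)\dv(aZ)\\
&+\int(\chi_F-\chi_A)\bigl(\dv X_\kappa-|Z|_a^2\bigr).
\end{align*}
The first term is nonnegative, because $\dv(aZ)=0$ in $A$, while $v-u=v\geq0$ and $\dv(aZ)\leq0$ outside $A$. The second is nonnegative by \eqref{sign}. Hence $(A,u)$ is a minimizer, and its singular set is $\{r=0\}$.

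This proves (2). To get (1), change variables by $Q$. Up to a constant factor, the energy becomes \eqref{energy} with $a=I$ and with the analytic elliptic norm $\nu\mapsto\phi(Q\nu)$.
\end{proof}

\end{document}
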